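# Triviality of the broken-phase coupling of λφ⁴ theory from the exact effective potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** The two-loop effective potential of four-dimensional λφ⁴ theory suggests, in some renormalization prescriptions, a broken phase that stays strongly coupled when the cutoff is removed. We examine this possibility with the exact effective potential of the lattice theory. We prove that the standard renormalized coupling of the broken phase obeys $3m^2/v_R^2\le C[\ln(\Lambda/m)]^{-\theta}$, where $C$ and $\theta>0$ are independent of all bare parameters. Infinite bare coupling is included. Hence no continuum limit has both a finite nonzero Higgs mass and a finite vacuum expectation value. The proof uses a matching inequality across the critical point to transfer the estimate of Aizenman and Duminil-Copin from the symmetric phase to the broken one. We also show that the massless effective potential is $o(\phi^4)$ at every bare coupling, and that the fluctuation field becomes Gaussian for all but a vanishing fraction of the backgrounds near the minimum.

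## 1 Introduction

In the Standard Model the Higgs self-coupling is measured by the ratio of the Higgs mass to the vacuum expectation value. The triviality bound on the Higgs mass [1] is the assertion that this ratio must vanish as the cutoff $\Lambda$ is removed. It is a statement about the broken phase. For the one-component model it is supported by the analysis of Lüscher and Weisz [2], who crossed the critical line with the perturbative renormalization group, and by simulations [3]. Neither is a proof.

There have also been proposals that the broken phase escapes triviality, starting from the Coleman–Weinberg potential [4] or its variational relatives [5]. Yang and Ruan [6] found that the two-loop potential has a stable symmetry-breaking minimum at strong coupling, with a negative beta function and a nonzero ultraviolet fixed point. The existence of this solution depends on the prescription, and they left open whether it survives higher orders. Five-loop potentials and summations of logarithms have since been studied [7], but these have no error control at strong coupling.

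On the rigorous side, triviality above four dimensions is due to Aizenman and Fröhlich [8], and in four dimensions to Aizenman and Duminil-Copin [9], with extensions by Panis [10]. These theorems concern the symmetric phase and the critical point. The two-point estimates of [11], and their recent extension to the Ising model in a field [12], also stop at the critical temperature. In the broken phase there are bounds on the magnetization [13, 14], and the transition is known to be continuous [13, 15]. To our knowledge, the vanishing of the renormalized coupling there has not been proved.

In this paper we prove it. For the nearest-neighbour lattice theory, throughout the broken phase,

$$
g\equiv\frac{3m^2}{v_R^2}\le\frac{C}{[\ln(\Lambda/m)]^{\theta}}\qquad(\Lambda/m\ge2). \tag{1}
$$

The constants are universal, so no tuning of the bare parameters avoids the bound. No loop expansion or subtraction scheme enters.

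We use the improved tree diagram bound of [9] as an input. Comparing different temperatures through correlation inequalities is an old method for critical exponents [13, 16, 17]. What is needed here is a comparison that loses no logarithm and is uniform in the bare coupling.

Section 2 defines the theory and lists the known results that we use. In Section 3 we bound the curvature of the effective potential by a vertex of the symmetric phase. Section 4 controls the field strength, proves (1), and treats the fluctuation field. Section 5 compares the result with the two-loop solution. Two auxiliary derivations are given in the appendices.

## 2 Regularization and renormalization

### 2.1 Lattice regularization

We work on $\mathbb Z^4$, in units where the inverse lattice spacing $\Lambda$ is 1. The weight of a field configuration is

$$
\exp\Big(\kappa\sum_{\langle xy\rangle}\phi_x\phi_y+h\sum_x\phi_x\Big)\prod_x d\rho(\phi_x),\qquad d\rho\propto e^{-\lambda\phi^4-b\phi^2}d\phi, \tag{2}
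$$

with $\lambda>0$ and $b$ real. This covers every bare mass and bare field strength. We also allow $\lambda=\infty$, where $\rho$ is a symmetric two-point (Ising) measure.

For $h>0$ the infinite-volume state is unique, and it is the limit of both free boxes and tori [19]. By $h=0$ we mean the limit $h\downarrow0$. A semicolon denotes a covariance. Put

$$
M=\langle\phi_0\rangle,\qquad G(x)=\langle\phi_0;\phi_x\rangle,\qquad \chi=\sum_xG(x),\qquad \xi^2=\frac1{2\chi}\sum_xx_1^2\,G(x).
$$

There is a critical value $\kappa_c\in(0,\infty)$ with the following properties [13, 14, 15, 18]. For $\kappa<\kappa_c$ and $h=0$, $G$ decays exponentially, and $\chi$ increases continuously to infinity as $\kappa\uparrow\kappa_c$. The vacuum expectation value $v=M(\kappa,0)$ is positive exactly when $\kappa>\kappa_c$.

We rescale the field so that $\kappa_c=1$. From now on $c$ and $C$ denote positive constants that are independent of $\lambda,b,\kappa,h$ and may change from line to line.

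### 2.2 Bare and renormalized quantities

The exact effective potential $V$ is the Legendre transform in $h$ of the logarithm of the partition function per site. It is constant on $[-v,v]$. For $M\ge v$ it satisfies $V'(M)=h$ and $V''(M)=1/\chi$, with derivatives taken from the right.

We renormalize at zero momentum, as in [2]. The expansion $\hat G(p)^{-1}=Z^{-1}(m^2+p^2+\dots)$ gives $m=1/\xi$ and $Z=\chi/\xi^2$. With $v_R=M/\sqrt Z$,

$$
g=\frac{3m^2}{v_R^2}=\frac{3\chi}{\xi^4M^2}=3Z^2\,\frac{V''(M)}{M^2}. \tag{3}
$$

This quantity does not depend on the normalization of $\phi$.

For $h>0$ both $\chi$ and $\xi$ are finite [20]. At $h=0$ the definition presupposes that they are finite. If they are not, there is no nonzero mass to bound.

### 2.3 Known inequalities

The first five results below are classical; see [18, 19].

**Griffiths.** For $h\ge0$, moments are nonnegative. They increase with $\kappa$, with $h$ and, for free boundary conditions, with the volume. Monomials in the fields are positively correlated.

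**GHS.** The connected two-point function decreases when any of the nonnegative local sources is increased. Consequently $M$ is concave in $h\ge0$, with right derivative $\chi$. If $M$ and $\chi$ are evaluated at $(\kappa,h)$, then

$$
h\chi\le M,\qquad M(\kappa,h_1)\le M+\chi h_1\quad\text{for all }h_1\ge0. \tag{4}
$$

**Lebowitz** [21]. Take two independent copies $\phi,\phi'$ with $h\ge0$, and set $t=(\phi+\phi')/\sqrt2$ and $q=(\phi-\phi')/\sqrt2$. Then

$$
\langle t_xt_yq_zq_w\rangle\le\langle t_xt_y\rangle\langle q_zq_w\rangle. \tag{5}
$$

In a symmetric state the connected four-point function $U_4$ is nonpositive. Together with Griffiths' inequality this gives, for any labelling of the points,

$$
0\le-U_4(x_1,x_2,x_3,x_4)\le G_{13}G_{24}+G_{14}G_{23}. \tag{6}
$$

**Lee–Yang** [16]. In a finite box, the partition function is proportional to $e^{Ah^2}\prod_j(1+h^2/y_j^2)$, with $A\ge0$ and $y_j>0$.

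**Infrared bound** [22]. On even tori and in infinite volume, for $p\ne0$,

$$
\hat G(p)\le\frac1{\kappa\,\hat p^2},\qquad \hat p^2=\sum_i2(1-\cos p_i). \tag{7}
$$

For $\kappa<1$ and $h=0$, monotonicity in $\kappa$ then gives $G(0)\le\int\frac{d^4p}{(2\pi)^4}\,\hat p^{-2}<1$.

**Improved tree diagram bound** ([9], Theorem 7.1). Let $\kappa<\kappa_c$ and $h=0$. Let $\xi_e$ be the exponential correlation length along an axis, and set

$$
B_\ell(\kappa)=\sum_{|x|_\infty\le\ell}G(x)^2 .
$$

If $1\le\ell\le\xi_e$ and the points $x,y,z,w$ are at mutual distances larger than $\ell$, then

$$
|U_4(x,y,z,w)|\le C\Big(\frac{B_0}{B_\ell}\Big)^{\theta}\kappa^2\sum_u\sum_{u',u''\sim u}G(x-u)\,G(u'-y)\,G(z-u)\,G(u''-w). \tag{8}
$$

Here $\sim$ denotes nearest neighbours. The constants $C$ and $\theta>0$ are the same for the whole Griffiths–Simon class, which contains all the measures in (2). Since $B_0\le B_\ell$, we may take $\theta\le1$. This is the exponent in (1).

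## 3 Effective potential and the broken phase

### 3.1 Matching across the critical point

At $\kappa=h=0$ we have $\chi=G(0)<1$. So for each $X\ge1$ there is a point $\kappa_X<1$ in the symmetric phase with $\chi(\kappa_X,0)=X$. At that point define the amputated four-point vertex

$$
\Gamma(X)=X^{-4}\sum_{y,z,w}|U_4(0,y,z,w)|.
$$

Differentiate the logarithm of the Lee–Yang product and use

$$
\frac{2h}{y^2+h^2}\ge\frac{2h}{y^2}-\frac{2h^3}{y^4}.
$$

The mean of $\sum_x\phi_x$ in a free box is therefore at least $k_2h+k_4h^3/6$, where $k_n$ are its cumulants at $h=0$. By Griffiths' inequality, the same mean divided by the volume is at most $M(\kappa_X,h)$.

By (6), $|U_4|$ is bounded, uniformly in the box, by a function that decays exponentially in the diameter of its arguments. The cumulants per site thus converge to $X$ and $-\Gamma(X)X^4$. We obtain Newman's bound [16],

$$
M(\kappa_X,h)\ge Xh-\tfrac16\,\Gamma(X)X^4h^3. \tag{9}
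$$

Now take any state with $\kappa\ge1$, $h\ge0$, $M>0$ and $\chi<\infty$. Choose $X\ge\max(4\chi,1)$ and $h_1=2M/X$. By (9), Griffiths' inequality and (4),

$$
2M-\tfrac43\,\Gamma(X)XM^3\le M(\kappa_X,h_1)\le M(\kappa,h_1)\le\tfrac32M. \tag{10}
$$

Comparing the two ends proves the matching inequality.

**Theorem 1.** *In every such state, $\Gamma(X)XM^2\ge3/8$ for all $X\ge\max(4\chi,1)$. In particular, if $\chi\ge1/4$,*

$$
\frac{3V''(M)}{M^2}=\frac3{\chi M^2}\le32\,\Gamma(4\chi). \tag{11}
$$

### 3.2 The vertex in the symmetric phase

At $(\kappa_X,0)$, reflection positivity gives $G(x)\le G(0)e^{-|x|_\infty/\xi_e}$ (Appendix A). Hence $X\le C(1+\xi_e)^4$. There is therefore a universal $X_0\ge1$ such that $\xi_e\ge X^{1/8}$ for $X\ge X_0$.

Let $X\ge X_0$ and $1\le\ell\le X^{1/8}$, and split the sum defining $\Gamma$ into two parts.

- Quadruples with all distances larger than $\ell$ contribute at most $C(B_0/B_\ell)^\theta X^4$, by (8).
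- In any other quadruple, label a close pair as $x_1,x_2$ and use (6). These contribute at most $12(2\ell+1)^4X^2$.

Since $B_0<1$,

$$
\Gamma(X)\le C\min\{1,\,B_\ell(\kappa_X)^{-\theta}\}+CX^{-3/2}. \tag{12}
$$

In particular $\Gamma(X)\le C$, and Theorem 1 gives

$$
XM^2\ge c\qquad\text{whenever }X\ge\max(4\chi,X_0). \tag{13}
$$

It follows that $\chi\ge c/M^2$ once $M$ is below a universal constant.

### 3.3 The massless potential

Fix $\rho$. Duminil-Copin and Panis proved that the bubble diverges at the critical point: $\sum_x\langle\phi_0\phi_x\rangle^2=\infty$ at $\kappa=1$, $h=0$ ([11], Theorem 1.8). Free-boundary correlations are left-continuous in $\kappa$. Letting $X\to\infty$ and then $\ell\to\infty$ in (12) therefore gives $\Gamma(X)\to0$. With (11) and $\chi\ge c/M^2$ we obtain the following.

**Corollary.** *For every bare coupling $0<\lambda\le\infty$,*

$$
\lim_{\phi\downarrow0}\ \sup_{\kappa\ge1}\ \frac{V''(\phi)}{\phi^2}=0 .
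$$

*At the massless point $\kappa=1$, this gives $V(\phi)-V(0)=o(\phi^4)$, and $M(1,h)/h^{1/3}\to\infty$ as $h\downarrow0$.*

The mean-field critical isotherm thus fails at every coupling, including in the Ising model. At weak coupling the precise logarithmic correction was found by Lohmann [23].

This argument is not uniform in $\lambda$, and it does not give the rate in (1). For both we must keep the factor $Z^2$ in (3).

## 4 A differential inequality analysis

If $Z$ is small, then $g$ is small by (3) and (13). If $Z$ is not small, the propagator of the broken phase has a large bubble. We will show that the bubble at the matching point is then also large, so that (12) is effective. A similar alternative is used within the symmetric phase in [9]. The new step is to carry it across the transition.

### 4.1 Field strength and the bubble

For $\kappa\ge1$ and finite $\chi,\xi$, Appendix A gives

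$$
\chi\le\xi^2+\tfrac14,\qquad \hat G(p)\ge\frac{Z}{m^2+|p|_1^2}-1\quad\text{for }|p|_1\le1. \tag{14}
$$

Let $\ell$ be an integer with $4\le\ell\le\xi$ and $Z\ell\ge10$. Put $w(x)=\prod_i(1-|x_i|/\ell)_+$. Its Fourier transform is a product of Fejér kernels. It is nonnegative, and $\hat w(k)\ge(\ell/2)^4$ for $|k|_1\le1/\ell$.

Suppose $1/\ell\le|p|_1\le\ell^{-1/2}$ and $|k|_1\le1/\ell$. Then (14) gives

$$
\hat G(p-k)\ge\frac Z{5|p|_1^2}-1\ge\frac Z{10|p|_1^2}.
$$

Since $\hat G\ge0$ everywhere, the Fourier transform of $wG$ is at least $cZ/|p|_1^2$ in this range of $p$. Parseval's identity and $0\le w\le1$ now yield

$$
\sum_{|x|_\infty\le\ell}G(x)^2\ge cZ^2\ln\ell. \tag{15}
$$

### 4.2 Transport to the symmetric phase

For use in Section 4.4, we allow $Z$ and $V''$ to be evaluated at different sources.

**Lemma.** *There is a universal $\chi_0\ge X_0$ with the following property. Let $\kappa\ge1$ and $0\le h\le h'$. Let $Z$ be the field strength at $(\kappa,h)$, and let $M'>0$ and $\chi'$ be evaluated at $(\kappa,h')$. If $\chi'\ge\chi_0$, then*

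$$
\frac{Z^2}{\chi'M'^2}\le\frac C{(\ln\chi')^{\theta}}. \tag{16}
$$

*Proof.* Put $N=\ln\chi'$ and $X=4\chi'$. By GHS, $\chi\ge\chi'$. So (14) gives $\xi^2\ge\chi'-\frac14$ and $Z\le2$. By (13), $\chi'M'^2\ge c$. Thus (16) is immediate if $Z\le1/N$ or if $\chi'M'^2\ge N$. We may assume

$$
Z>1/N,\qquad \chi'M'^2<N. \tag{17}
$$

*(1) The matching point is close to $\kappa$.* On a torus of side $L$, for all positive values of the two parameters,

$$
M_L\le h\chi_L+2M_L(8\kappa M_L+h)\,\partial_\kappa(\kappa M_L). \tag{18}
$$

This is a form of the Aizenman–Barsky–Fernández inequality [14]. We need constants independent of $\rho$, so a derivation is included in Appendix B. With $K_L=M_L/h$, it reads

$$
-\frac{\partial\ln K_L}{\partial\ln h}\le\partial_\kappa\big[8(\kappa M_L)^2+2h\kappa M_L\big]. \tag{19}
$$

Let $K$ be the infinite-volume limit of $K_L$. Set $h_1=2M'/X$ and $h_0=cX^{-3/2}$ with $c$ small. By (10), (9) and $\Gamma\le C$,

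$$
K(\kappa,h_1)\le\tfrac34X,\qquad K(\kappa_X,h_0)\ge\tfrac78X.
$$

The function $K_L$ increases in its first argument and decreases in its second. In particular $h_0<h_1$. By (17), $h_1/h_0\le C\sqrt N$.

Integrate (19) over $\ln h$ from $\ln h_0$ to $\ln h_1$, and over the hopping parameter from $\kappa_X$ to $\bar\kappa=\min(\kappa,2)$. Using monotonicity and letting $L\to\infty$, we get

$$
(\bar\kappa-\kappa_X)\ln\tfrac76\le\big[32M(\kappa,h_1)^2+4h_1M(\kappa,h_1)\big]\ln\frac{h_1}{h_0}\le CM'^2N\le\frac{CN^2}{\chi'}.
$$

For large $\chi_0$ this makes $\bar\kappa-\kappa_X$ less than $1/2$. Since $\kappa_X<1\le\kappa$, we conclude that $\bar\kappa=\kappa$ and

$$
\kappa_X>\tfrac12,\qquad \kappa-\kappa_X\le CN^2/\chi'. \tag{20}
$$

*(2) The propagator is nearly dominated by the one at the matching point.* We vary the hopping parameter from $\kappa_X$ to $\kappa$ at the fixed source $h_2=M'/\chi'$. This path avoids the critical point.

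By (4), $h_2\ge h'$ and $M(\kappa,h_2)\le2M'$. On a large torus we therefore have, along the whole path,

$$
M_L\le3M',\qquad \chi_L\le M_L/h_2\le3\chi'.
$$

In the duplicated variables,

$$
\langle\phi_0\phi_x;\phi_u\phi_y\rangle=\tfrac12\big\langle(t_0q_x+q_0t_x)(t_uq_y+q_ut_y)\big\rangle .
$$

Apply (5) to each of the four terms, with $\langle qq\rangle=G_L$ and $\langle tt\rangle=G_L+2M_L^2$. Summing over the bonds $\langle uy\rangle$ and using the Cauchy–Schwarz inequality gives

$$
\partial_\kappa\langle\phi_0\phi_x\rangle_L\le8\sum_uG_L(u)^2+16M_L^2\chi_L. \tag{21}
$$

By (7) and (20), $\hat G_L(p)\le\min(3\chi',2/\hat p^2)$. So the first term of (21) is at most $CN$ for large $L$. The second is at most $CN$ by (17). Integrating and using (20),

$$
\langle\phi_0\phi_x\rangle_{\kappa,h_2}\le\langle\phi_0\phi_x\rangle_{\kappa_X,h_2}+CN^3/\chi'.
$$

By Griffiths' inequality the left side is at least $G_{\kappa,h}(x)$. By GHS the first term on the right is at most $G_{\kappa_X,0}(x)+4M'^2$. Hence, for every $x$,

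$$
G_{\kappa,h}(x)\le G_{\kappa_X,0}(x)+CN^3/\chi'. \tag{22}
$$

*(3) Conclusion.* Take $\ell=\lfloor\chi'^{1/8}\rfloor$. For large $\chi_0$ the conditions of both (12) and (15) hold. By (15), (22) and the triangle inequality,

$$
B_\ell(\kappa_X)^{1/2}\ge cZ\sqrt N-CN^3\chi'^{-3/4}.
$$

Because $Z>1/N$, the last term is negligible, and $B_\ell(\kappa_X)\ge cZ^2N$. Now (11) and (12) give

$$
\frac{Z^2}{\chi'M'^2}\le CZ^{2-2\theta}N^{-\theta}+C\chi'^{-3/2}\le CN^{-\theta},
$$

since $Z\le2$ and $\theta\le1$. ∎

### 4.3 Non-existence of a strong-coupling continuum limit

**Theorem 2.** *There is a universal $C$ with the following property. For every measure (2), every $\kappa\ge\kappa_c$ and $h\ge0$ with $M>0$ and finite $\chi,\xi$, and every $R\ge\max(\xi,2)$,*

$$
\frac{3\chi}{R^4M^2}\le\frac C{(\ln R)^\theta}. \tag{23}
$$

*For $h=0$ and $R=\xi=\Lambda/m$, this is the bound (1).*

*Proof.* Suppose first that $\chi\ge\max(R,\chi_0)$. The left side of (23) is at most $g=3Z^2/(\chi M^2)$, and the Lemma with $h'=h$ gives the result.

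Otherwise take $X=4\max(R,\chi_0)\le CR$ in (13). The left side of (23) is then at most $CX^2/R^4\le C/R^2$. ∎

The same bound holds on shell. Suppose the lowest state in the propagator is a particle of mass $m_H$. It contributes a term $Z_H/(\hat m_H^2+\hat k^2)$ to $\hat G(ke_1)$, where $\hat m_H=2\sinh(m_H/2)$. The spectral representation (A.2) gives $\xi\le1/\hat m_H$ and $Z_H\le\chi\hat m_H^2$. For $\hat m_H\le1/2$, the choice $R=1/\hat m_H$ in (23) yields

$$
\frac{3\hat m_H^2}{v^2/Z_H}\le\frac C{[\ln(1/\hat m_H)]^\theta}.
$$

### 4.4 Fluctuations near the minimum

Theorem 2 controls one coupling. The convexity of $V'$ lets us control the whole distribution of the fluctuation field for most backgrounds. In the state with $M=\phi$, define the normalized smeared field

$$
\Psi(f)=\chi^{-1/2}\xi^{-2}\sum_xf_x(\phi_x-M).
$$

**Theorem 3.** *Let $\kappa\ge1$. Let $\phi_*\ge v$ be positive and below a universal constant, and put $\eta=[\ln(1/\phi_*)]^{-\theta/4}$. For all $\phi\in(\phi_*,2\phi_*]$ outside a set of length at most $\eta\phi_*$, and all finitely supported $f\ge0$,*

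$$
0\le\tfrac12\langle\Psi(f)^2\rangle-\ln\langle e^{\Psi(f)}\rangle\le C\eta\,\|f\|_\infty\,\xi^{-4}\sum_xf_x^2. \tag{24}
$$

*Proof.* The function $\mu=\sqrt{V''}=\chi^{-1/2}$ is continuous and nondecreasing on $[\phi_*,3\phi_*]$. By (13), the susceptibility at $3\phi_*$ is at least $c/\phi_*^2$. The Lemma with $M'=3\phi_*$ therefore gives, for each $\phi$ in question,

$$
Z(\phi)\,\mu(3\phi_*)\le C\eta^2\phi_*. \tag{25}
$$

Put $A=\mu(3\phi_*)/(\eta\phi_*)$. By the rising sun lemma for monotone functions,

$$
\mu(\phi+s)-\mu(\phi)\le As\quad\text{for all }0\le s\le\phi_*, \tag{26}
$$

except for $\phi$ in a set of length at most $\mu(3\phi_*)/A=\eta\phi_*$. Fix $\phi$ outside this set, and let $h$ be its source.

For $0\le\tau\le1$, the weight $e^{\tau\Psi(f)}$ adds local sources between $0$ and $\delta=\|f\|_\infty\chi^{-1/2}\xi^{-2}$. By GHS, the tilted propagator lies pointwise between $G_{h+\delta}$ and $G_h$. The difference $G_h-G_{h+\delta}$ is nonnegative and sums to $\chi(h)-\chi(h+\delta)$. So the variance of $\Psi(f)$ drops by an amount between $0$ and $D\,\xi^{-4}\sum_xf_x^2$, where

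$$
D=1-\chi(h+\delta)/\chi(h).
$$

Since $\ln\langle e^\Psi\rangle=\int_0^1(1-\tau)\,\mathrm{Var}_\tau(\Psi)\,d\tau$, it remains to show that $D\le C\eta\|f\|_\infty$.

By concavity, $M(h+\delta)\le\phi+s$ with $s=\chi\delta=\|f\|_\infty Z\mu(\phi)$. If $s\le\phi_*$, then (26) and (25) give

$$
D\le1-\frac{\mu(\phi)^2}{\mu(\phi+s)^2}\le\frac{2As}{\mu(\phi)}=2AZ\|f\|_\infty\le C\eta\|f\|_\infty .
$$

If $s>\phi_*$, then $D\le1<s/\phi_*\le C\eta^2\|f\|_\infty$ by (25). ∎

Consider any sequence of such non-exceptional states with $\phi_*\to0$. Take $f_x=F(x/\xi)$, with $F\ge0$ continuous, compactly supported and not identically zero. The variance of $\Psi(f)$ stays bounded above and away from zero, because $\chi(1-\xi^2p^2)\le\hat G(p)\le\chi$.

By (24), every joint limit of finitely many such variables has a Gaussian Laplace transform on the positive orthant, and is therefore Gaussian. Signed $F$ follow by linearity. With $\phi_*=v$, non-exceptional backgrounds exist in $(v,(1+2\eta)v]$, so they can be chosen with $\phi/v\to1$.

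## 5 Discussion and summary

We can now test the two-loop solution. In the notation of [6], $\lambda$ is the renormalized coupling and $\alpha$ labels the prescription. The curvature at the nonzero minimum is

$$
V''=\frac{18\lambda^2\Omega^2\sqrt\Delta}{(2\pi)^4},\qquad \Omega^2=12\lambda\phi^2,\qquad \Delta=\tfrac13\Big[4-36\alpha-\Big(1+\frac{4\pi^2}\lambda\Big)^2\Big].
$$

The minimum is stable when $\sqrt\Delta\ge3$, that is, when $\lambda$ is at least the fixed-point value $\hat\lambda_{cr}>0$. With the canonical kinetic term used there,

$$
g_{\text{two-loop}}=\frac{81\lambda^3\sqrt\Delta}{2\pi^4}\ge\frac{243\,\hat\lambda_{cr}^3}{2\pi^4}.
$$

For the $\overline{\rm MS}$ value $\hat\lambda_{cr}=5.2024$ of [6], the right side is about 176.

Every prescription with stable symmetry breaking thus predicts a nonzero $g$ after the cutoff has been removed. A finite change of field strength does not alter this. Theorem 2 shows that no limit of the lattice theory has this property, whatever path the bare parameters follow. The strongly coupled two-loop solution and its fixed point are therefore not realized by the exact theory in this regularization.

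Our results have three limitations. First, we have no numerical values for $C$ and $\theta$. The renormalization group predicts $\theta=1$ [2], and any improvement of the exponent in (8), up to that value, passes directly to (1). Second, Theorem 2 holds at the vacuum itself, but Theorem 3 allows an exceptional set of backgrounds. We have not proved Gaussianity of the whole field exactly at $h=0$. Third, the proof concerns one field component with nearest-neighbour interaction and positive bare coupling. It does not cover $O(N)$ models or other regularizations.

In summary, the curvature of the exact effective potential in the broken phase is bounded by the four-point vertex of the symmetric phase at a comparable susceptibility. As a result, the ratio of the Higgs mass to the renormalized vacuum expectation value vanishes at least as fast as a power of $1/\ln(\Lambda/m)$, uniformly in all bare parameters.

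## Appendix A

Here we derive (14). The axial argument is standard [17, 18]. The diagonal argument follows Section 5 of [9], applied to the connected function.

The states are invariant under the lattice symmetries. They are reflection positive in the planes $x_1=0$, $x_1=\frac12$, $x_1-x_2=0$ and $x_1-x_2=1$, because each state is a limit of free-boundary states in regions symmetric under the given reflection.

Let $(H,d)$ be either $(\{x_1=0\},e_1)$ or $(\{x_1=x_2\},e_1-e_2)$. Translation by $d$ then acts as a positive self-adjoint contraction. For any finite linear combination of the fields $\phi_y-M$ with $y\in H$, the correlation with its translate by $nd$ has the form $\int_0^1t^{|n|}d\nu(t)$ with $\nu\ge0$. For a single field, this and the Cauchy–Schwarz inequality give

$$
G(x)\le G(|x|_\infty e_1)\le G(0)e^{-|x|_\infty/\xi_e}.
$$

If $G$ is summable, we can let the linear combination tend to a plane wave on $H$. Summing over $n$ gives

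$$
\sum_{x\in H+\mathbb Zd}G(x)e^{ip\cdot x}=\int_{[0,1)}\frac{1-t^2}{1-2t\cos(p\cdot d)+t^2}\,d\nu(t), \tag{A.1}
$$

where $\nu\ge0$ depends only on the restriction of $p$ to $H$.

In the axial case take $p=ke_1$ and $y=t/(1-t)^2$. Then

$$
\hat G(ke_1)=\chi\int\frac{dP(y)}{1+y\hat k^2}\ge\frac\chi{1+\xi^2\hat k^2}=\frac Z{m^2+\hat k^2}. \tag{A.2}
$$

Here $P$ is a probability measure with mean $\xi^2$, and we used Jensen's inequality. At $k=\pi$, (7) with $\kappa\ge1$ gives $\chi/(1+4\xi^2)\le\frac14$. This is the first part of (14).

In the diagonal case the left side of (A.1) equals $\frac12[\hat G(p)+\hat G(p+\Pi)]$, with $\Pi=(\pi,\pi,0,0)$. It decreases with $|p_1-p_2|\in[0,\pi]$ at fixed $p_1+p_2$, $p_3$ and $p_4$. By symmetry we may assume that all $p_i\ge0$. For $|p|_1\le1$, (7) gives $\hat G(p+\Pi)\le\frac14$. Since $\hat G\ge0$,

$$
\hat G(p)\ge\hat G(p_1+p_2,0,p_3,p_4)-\tfrac14 .
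$$

Repeating this for the third and fourth coordinates gives $\hat G(p)\ge\hat G(|p|_1e_1)-\frac34$. With (A.2), this is the second part of (14).

## Appendix B

Here we derive (18). We follow the method of Duminil-Copin and Tassion [24], applied to whole blocks of spins. The subscript $L$ is dropped.

On a fixed torus, the moments of (2) are limits of those of an Ising model with $\phi_x=a\sum_{i\in\mathcal B_x}\sigma_i$, where the $\mathcal B_x$ are identical ferromagnetic blocks [19]. It suffices to treat this model. Spins in neighbouring blocks have coupling $J_{ij}=\kappa a^2$. The source is a coupling $ha$ to a ghost spin $\mathfrak g$.

We use random currents and the switching lemma [8, 18]. Let $[A;E]$ be the total weight of pairs of currents with $\partial n_1=A$, $\partial n_2=\emptyset$ and $n_1+n_2\in E$, divided by the squared partition function. Repeated sources cancel in pairs. Let $\mathbb P=[\emptyset;\,\cdot\,]$, with expectation $\mathbb E$. Let $S$ be the set of vertices not connected to $\mathfrak g$ in $n_1+n_2$. The switching lemma gives

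$$
\langle\sigma_o;\sigma_i\rangle=[\{o,i\};o\in S],\qquad\langle\sigma_o;\sigma_i\sigma_j\rangle=[\{o,i,j,\mathfrak g\};o\in S]. \tag{B.1}
$$

Let $\langle\cdot\rangle_S$ keep only the couplings inside $S$, and set $\langle\sigma_o\sigma_i\rangle_S=0$ unless $o,i\in S$. For any event $E$ determined by $S$, conditioning on $S$ gives

$$
\mathbb E\big[\mathbf 1_E\langle\sigma_o\sigma_i\rangle_S\big]=[\{o,i\};o\in S,\,E]. \tag{B.2}
$$

Put $Q=2(8\kappa M+h)$. In the model restricted to any vertex set $T$ containing $\mathfrak g$, we claim that

$$
\mathbb P_T(\mathcal B_y\leftrightarrow\mathfrak g)\le Qa\sum_{j\in\mathcal B_y\cap T}\langle\sigma_j\rangle_T. \tag{B.3}
$$

Indeed, a path from $\mathfrak g$ first enters $\mathcal B_y$ through some edge $kj$, with $k\notin\mathcal B_y$. One of the two currents is positive on this edge, and at the cost of a factor 2 we may assume it is $n_1$. Lower $n_1$ by one there. This costs at most a factor $J_{jk}$, creates the sources $\{j,k\}$, and leaves $k$ connected to $\mathfrak g$. By switching, the resulting sum is at most $\langle\sigma_j\rangle_T\langle\sigma_k\rangle_T$. Finally, Griffiths' inequality gives $\sum_{k\notin\mathcal B_y}J_{jk}\langle\sigma_k\rangle_T\le a(8\kappa M+h)$. This proves (B.3).

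Condition on the cluster of $o$, and apply (B.3) in its complement. This gives

$$
[\{o,i\};o\in S,\,\mathcal B_y\leftrightarrow\mathfrak g]\le Qa\sum_{j\in\mathcal B_y}[\{o,i,j,\mathfrak g\};\,o,i\in S,\ j\notin S]. \tag{B.4}
$$

The Simon–Lieb inequality [24] states that, for a vertex set $U$ containing $o$ but not $\mathfrak g$,

$$
\langle\sigma_o\rangle\le\sum_{i\in U,\ j\notin U}\langle\sigma_o\sigma_i\rangle_U\,J_{ij}\,\langle\sigma_j\rangle,\qquad \langle\sigma_{\mathfrak g}\rangle=1 .
$$

Take $U$ to be the union of the blocks contained in $S$. No edge inside a block leaves $U$, and correlations in $U$ are at most those in $S$. Therefore

$$
M\,\mathbf 1[\mathcal B_0\subset S]\le a^2\sum_{o\in\mathcal B_0}\sum_u\sum_{i\in\mathcal B_u}\langle\sigma_o\sigma_i\rangle_S\Big(h+\kappa M\sum_{y\sim u}\mathbf 1[\mathcal B_y\leftrightarrow\mathfrak g]\Big).
$$

Now take the expectation $\mathbb E$.

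- The left side is at least $M(1-QM)$, by (B.3).
- The term containing $h$ equals $h\chi$, by (B.1) and (B.2).
- For the last term use (B.2) and (B.4). The two orientations of an edge $ij$ give disjoint events, so by (B.1) they sum to at most $\langle\sigma_o;\sigma_i\sigma_j\rangle$. This term is thus at most $\kappa MQ\,\partial_\kappa M$.

Altogether $M\le h\chi+QM(M+\kappa\,\partial_\kappa M)$, which is (18).
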